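\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\def\C{\mathbb C}\def\R{\mathbb R}\def\P{\mathbb P}
\def\cC{\mathcal C}\def\cM{\mathcal M}\def\cN{\mathcal N}
\def\ol{\overline}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\CH}{CH}

\title{Chow quotients of $\C^*$-actions and the Hodge theory of Bruhat intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

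\begin{document}

\begin{abstract}
We determine the rational cohomology ring of the Chow quotient of a rational homogeneous variety by an arbitrary $\C^*$-action. For regular actions on complete flag varieties, the answer makes sense for every Bruhat interval in every Coxeter group. We prove that the resulting ring always satisfies the hard Lefschetz theorem and the Hodge--Riemann relations, and that its Hilbert series is the Chow polynomial of Ferroni, Matherne and Vecchi. In particular, these rings determine the Kazhdan--Lusztig polynomials.
\end{abstract}

\maketitle

\section{Introduction}

The varieties of complete quadrics and complete collineations were invented to solve enumerative problems. This requires a set of cycles that spans their cohomology, and a rule for intersecting them (see \cite{DP}). Thaddeus showed in \cite{Tha} that these varieties are Chow quotients, in the sense of Kapranov \cite{Kap}, of rational homogeneous varieties by $\C^*$-actions.

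Occhetta and Sol\'a Conde proposed in \cite{OS} to study them in this wider setting. For an equalized action on a convex variety of Picard number $1$, they proved that the boundary of the Chow quotient has simple normal crossings, and computed its nef cone and canonical class. According to the recent preprint \cite{Hom}, which we do not use, all such varieties are homogeneous.

Our first result passes from divisors to the whole cohomology ring, with no restriction on the Picard number or on the action. For two fixed-point components, we write $Y<Y'$ if some $1$-dimensional orbit has sink in $Y$ and source in $Y'$. We denote by $\cC(Y,Y')$ the normalized Chow quotient of the closure of the union of these orbits. For the two extremal components, this is the Chow quotient of the variety itself.

\begin{theorem}\label{thm:main1}
Let $X$ be a rational homogeneous variety with a $\C^*$-action, and let $Y<Y'$. The rational Chow ring of $\cC(Y,Y')$ is isomorphic to its cohomology ring. It is spanned by the boundary strata, decorated with Schubert classes of the fixed-point components. All intersection numbers of these classes are determined by the Bruhat order and the cohomology rings of the fixed-point components, through the equations of Proposition~\ref{prop:pde}.
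\end{theorem}

For a regular cocharacter $\lambda$ acting on $G/B$, those equations become a recursion that makes sense for any Coxeter group $W$. Let $\lambda$ be a linear form which is positive on the simple roots, and set $a_w=-\langle w\rho,\lambda\rangle$ (see Section~\ref{ssec:bruhat}). For $u<v$ in the Bruhat order, put $d(u,v)=\ell(v)-\ell(u)-1$. We define polynomials $V_{uv}$ in variables $x_w$, $w\in[u,v]$. If $d(u,v)=0$, then $v=s_\beta u$ for a positive root $\beta$, and we set $V_{uv}=1/\langle\beta,\lambda\rangle$. Otherwise,
\begin{equation}\label{eq:rec}
V_{uv}=\frac1{d(u,v)}\sum_{u<w<v}\left(x_w-\frac{(a_v-a_w)x_u+(a_w-a_u)x_v}{a_v-a_u}\right)V_{uw}V_{wv}.
\end{equation}
Writing $\partial_w=\partial/\partial x_w$, we define the \emph{Chow ring of the interval} $[u,v]$ as
\[
A(u,v):=\R[\partial_w\mid w\in[u,v]]/\Ann(V_{uv}).
\]
If $W$ is a Weyl group and $\lambda$ is a cocharacter, then $A(u,v)\simeq H^*(\cC(u,v),\R)$ (Corollary~\ref{cor:weyl}). For a general Coxeter group there is no flag variety.

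Ferroni, Matherne and Vecchi \cite{FMV} attached to every Bruhat interval a \emph{Chow polynomial}, defined from the Kazhdan--Lusztig $R$-polynomials by
\begin{equation}\label{eq:chowpol}
H_{vv}=1,\qquad H_{uv}=\sum_{u<w\le v}\frac{R_{uw}(q)}{q-1}\,H_{wv}\quad(u<v).
\end{equation}
Their model was the Hilbert series of the Chow ring of a matroid. They proved that $H_{uv}$ is unimodal, using the positivity theorem of Elias and Williamson \cite{EW}. We know of no earlier construction of a ring behind these polynomials. Our main result is the analogue for Coxeter groups of the theorem of Adiprasito, Huh and Katz \cite{AHK} for matroids. Ample classes are introduced in Definition~\ref{def:ample}; an example is $-\sum a_w^2\partial_w$.

\begin{theorem}\label{thm:main2}
Let $u<v$ be elements of any Coxeter group, and let $d=d(u,v)$. Then $A=A(u,v)$ is a Poincar\'e duality algebra of degree $d$, generated in degree $1$, with Hilbert series $H_{uv}(q)$. For every ample class $L\in A^1$ and every $k\le d/2$:
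\begin{itemize}
\item the map $L^{d-2k}\colon A^k\to A^{d-k}$ is an isomorphism;
\item the form $(-1)^k\int\alpha^2L^{d-2k}$ is positive definite on the kernel of $L^{d-2k+1}$ in $A^k$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:main}
Write $H_{uv}=\sum h_kq^k$.
\begin{enumerate}
\item The number $h_k$ is the dimension of the span of the partial derivatives of order $k$ of $V_{uv}$. These dimensions, over all intervals, determine the Kazhdan--Lusztig polynomials.
\item The sequence $(h_0,h_1-h_0,\dots,h_{\lfloor d/2\rfloor}-h_{\lfloor d/2\rfloor-1})$ is the Hilbert function of a graded algebra generated in degree $1$.
\item For $u<w<v$, we have $H_{uv}\ge H_{uw}H_{wv}$ coefficientwise.
\end{enumerate}
\end{corollary}

The proof of Theorem~\ref{thm:main2} uses neither geometry nor Soergel bimodules, but it is guided by the following picture. Let $s$ be a simple reflection with $u<us$ and $v<vs$. The $\P^1$-bundle $G/B\to G/P_s$ maps $\cC(u,v)$, $\cC(us,vs)$ and $\cC(u,vs)$ to one and the same Chow quotient. The first two maps are sequences of blowups in codimension $2$; the third also involves a $\P^1$-fibration. We construct these operations directly on the rings. Going down along the first map and up along the other two gives an induction on $\ell(v)$.

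Several of our tools are borrowed. Describing a cohomology ring by a volume polynomial goes back to Pukhlikov and Khovanskii \cite{PK}. Br\"and\'en and Leake \cite{BL} used a recursion of the shape \eqref{eq:rec} for matroids. The alternation between the Lefschetz and Hodge--Riemann properties is McMullen's \cite{McM}, as used in \cite{AHK}. Our decomposition is analogous to the semismall decomposition of \cite{BHMPW}, and its combinatorics resembles Reading's construction of Bruhat intervals \cite{Rea}. Spaces of invariant stable maps were studied in \cite{Tha,MM}.

\section{Background material}

\subsection{$\C^*$-actions on rational homogeneous varieties}\label{ssec:actions}

Varieties are complex, and Chow groups and cohomology have rational coefficients. We refer to \cite{Bri} for Schubert and Richardson varieties.

We may write $X=G/P$, with $T\subset B\subset P$, so that the action is given by a dominant cocharacter $\lambda$ of $T$. It defines opposite parabolic subgroups $Q^+\supset B$ and $Q^-\supset B^-$, with Levi subgroup $M$. Every fixed-point component $Y$ is $M$-homogeneous. The source of a point $x$ is $\lim_{t\to0}tx$, and its sink is $\lim_{t\to\infty}tx$. The sets $X^+(Y)$ and $X^-(Y)$ of points with source, respectively sink, in $Y$ are the orbits $Q^\pm Y$. For $Y<Y'$, the intersection
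\[
R(Y,Y'):=X^-(Y)\cap X^+(Y')
\]
is transversal. It is open in a Richardson variety, hence irreducible.

For a $T$-fixed point $w\in Y$, we denote by $X_w$ and $X^w$ the closures of its orbits under $B$ and $B^-$, and by $Y_w$ and $Y^w$ the corresponding Schubert varieties of $Y$. The $B$-orbit of $w$ is the inverse image in $X^+(Y)$ of the open cell of $Y_w$, and similarly for $B^-$.

We fix a very ample line bundle $L$ and denote by $a_Y$ its weight on $Y$. The sign is chosen so that the orbit map $\P^1\to X$ of a point of $R(Y,Y')$ has $L$-degree $a_{Y'}-a_Y>0$.

\subsection{Coxeter groups}\label{ssec:bruhat}

Let $(W,S)$ be a Coxeter system. Since we work with one interval at a time, we may assume that $S$ is finite. We fix a real reflection representation with linearly independent simple roots $\alpha_s$ and linearly independent simple coroots $\alpha_s^\vee$. The numbers $\langle\alpha_s,\alpha_t^\vee\rangle$ are $-2\cos(\pi/m_{st})$; for a Weyl group we also allow the Cartan integers. We choose $\lambda$ with $\langle\alpha_s,\lambda\rangle>0$ and $\rho$ with $\langle\rho,\alpha_s^\vee\rangle=1$, for all $s\in S$.

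We write $u\lessdot v$ for a cover. Then $v=us_\alpha$ with $\alpha$ and $u\alpha$ positive, and we set
\[
c(u,v):=\alpha^\vee,\qquad \gamma_{uv}:=1/\langle u\alpha,\lambda\rangle=V_{uv}>0.
\]
For a weight $\mu$, let $f_\mu(w)=-\langle w\mu,\lambda\rangle$. For every cover,
\begin{equation}\label{eq:chev}
\gamma_{uv}\bigl(f_\mu(v)-f_\mu(u)\bigr)=\langle\mu,c(u,v)\rangle.
\end{equation}
In particular, $a=f_\rho$ is strictly increasing. We denote by $\cN$ the space of functions on $W$ spanned by the constants and the $f_\mu$, and by $\delta_w$ the indicator function of $w$.

We use freely the lifting property \cite[Proposition~2.2.7]{BB}: if $u<v$, $u<us$ and $vs<v$, then $us\le v$ and $u\le vs$.

\subsection{Poincar\'e duality algebras}\label{ssec:pd}

A \emph{Poincar\'e duality algebra} of degree $d$ is a finite-dimensional commutative graded real algebra $A=A^0\oplus\dots\oplus A^d$, with $A^0=\R$ and a linear form $\int\colon A^d\to\R$ such that the pairings $A^k\times A^{d-k}\to\R$ are perfect.

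A nonzero homogeneous polynomial $F$ of degree $d$ on a vector space $U$ defines such an algebra: $A(F)=\Sym(U)/\Ann(F)$, where $U$ acts by derivations and $\int p=p\cdot F$. Conversely, if $\Sym(U)$ surjects onto a Poincar\'e duality algebra in which $\int p=p\cdot F$, then that algebra is $A(F)$.

We say that $(A,L)$ satisfies HL if the first displayed property of Theorem~\ref{thm:main2} holds for all $k$, and HR if both do. For $d=0$, HR means $\int1>0$.

\begin{lemma}[\textit{cf.} {\cite[Section~7]{AHK}}]\label{lem:std}\leavevmode
\begin{enumerate}
\item HL is an open condition. In a connected family of pairs satisfying HL, either all satisfy HR or none does.
\item If $(A,L)$ and $(A',L')$ satisfy HR, so does $(A\otimes A',L\otimes1+1\otimes L')$.
\item Let $A$ be generated by $D_i\in A^1$, and let $L=\sum c_iD_i$ with all $c_i>0$. If every $A/\Ann(D_i)$, with the form $p\mapsto\int D_ip$, satisfies HR for $L$, then $(A,L)$ satisfies HL.
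\end{enumerate}
\end{lemma}

\begin{proof}
HL says that the forms $\int\alpha\alpha'L^{d-2k}$ on $A^k$ are nondegenerate, and HR prescribes their signatures. This gives (1). For (2), the Lefschetz decomposition reduces the claim to the cohomology of $\P^m\times\P^n$.

For (3), let $2k<d$ and let $\alpha\in A^k$ satisfy $L^{d-2k}\alpha=0$. Its image in each $A/\Ann(D_i)$ is primitive, and $\sum c_i\int D_i\alpha^2L^{d-1-2k}=0$. By HR, $D_i\alpha=0$ for every $i$. Hence $\alpha=0$ by duality.
\end{proof}

\section{Chow quotients of rational homogeneous varieties}

Throughout this section we use the notation of Section~\ref{ssec:actions}.

\subsection{Boundary divisors}

A \emph{broken orbit} from $Y$ to $Y'$ is an equivariant map $f\colon C\to X$, where $C$ is a chain of projective lines with the standard action on each component, the source of each being the sink of the next. We require that no component be contracted, and that the sink $p$ and the source $p'$ of $C$ map to $Y$ and $Y'$. Broken orbits are $2$-pointed stable maps. We denote their stack by $\cM(Y,Y')$, the evaluations at $p,p'$ by $\ev,\ev'$, and the cotangent classes at these points by $\psi,\psi'$. The evaluations are $M$-equivariant, so they are locally trivial fibrations onto $Y$ and $Y'$.

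The following is the argument of \cite[Section~3.1]{OS}, applied to stable maps.

\begin{proposition}\label{prop:smooth}
For $Y<Y'$, the stack $\cM(Y,Y')$ is a smooth, proper, irreducible Deligne--Mumford stack, with coarse space $\cC(Y,Y')$. The complement of $[R(Y,Y')/\C^*]$ is a simple normal crossing divisor, with components
\[
D_Z\simeq\cM(Y,Z)\times_Z\cM(Z,Y'),\qquad Y<Z<Y'.
\]
The normal bundle of $D_Z$ has class $-\psi'\otimes1-1\otimes\psi$, and
\begin{equation}\label{eq:LP}
\sum_Z D_Z=\psi+\psi',\qquad \sum_Z a_ZD_Z-a_Y\psi-a_{Y'}\psi'=\ev'^*L-\ev^*L.
\end{equation}
\end{proposition}

\begin{proof}
Since $X$ is convex, the stack of $2$-pointed stable maps of genus $0$ is smooth, and its tangent space surjects onto the sum of the smoothing spaces of the nodes \cite{FP}. Its $\C^*$-fixed locus is smooth, with tangent space the part of weight zero \cite{GP}.

Let $F$ be a connected component of the fixed locus containing a broken orbit. The smoothing space of each node of that orbit has weight zero, so its nodes can be smoothed independently in $F$. Hence irreducible curves are dense in $F$. At every node of every member of $F$, the two branches therefore have opposite weights. The tangent weight at $p$ is constant on $F$, and a component with nontrivial action has only two fixed points. Starting from $p$, we see that every member of $F$ is a broken orbit. As $R(Y,Y')$ is irreducible, $F=\cM(Y,Y')$.

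The weights $a_Z$ increase strictly along a chain, so a broken orbit has at most one node over $Z$. This gives the description of the boundary. The coarse space is normal, and the cycle map is finite and birational onto its image, because a broken orbit is determined by its support. So the coarse space is $\cC(Y,Y')$. Finally, \eqref{eq:LP} is the restriction of the divisor relations of \cite[Theorem~1]{LP}.
\end{proof}

\subsection{Generators}

The boundary stratum of a chain $Y=Y_0<\dots<Y_k=Y'$ has evaluation maps $\ev_i$ to the $Y_i$. A \emph{decorated stratum} is the pushforward to $\cM(Y,Y')$ of a class $\prod\ev_i^*\alpha_i$, with $\alpha_i\in\CH^*(Y_i)$.

\begin{lemma}\label{lem:kunneth}
For every scheme $\Sigma$ of finite type over $Y$, the group $\CH_*(\Sigma\times_YR(Y,Y'))$ is spanned by pullbacks of cycles on $\Sigma$, capped with classes pulled back from $Y'$.
\end{lemma}

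\begin{proof}
Let $y\in Y$ be a $T$-fixed point, and let $R_y$ be the fiber of $R(Y,Y')$ over $y$. Let $N$ be the unipotent radical of the parabolic subgroup opposite to the stabilizer of $y$; then $N\simeq Ny$ is open in $X$. Write $N=N_{\ge0}N_{<0}$ according to the sign of $\lambda$ on the roots. The points with sink $y$ form $N_{<0}\,y$, and $N_{\ge0}\subset Q^+$ preserves $X^+(Y')$. As in \cite[Lemma~A.4]{KL}, it follows that
\[
N_{\ge0}\times R_y\simeq X^+(Y')\cap Ny.
\]

The variety $X^+(Y')$ is paved by affine spaces, which are the inverse images of the Schubert cells of $Y'$. So, for any $\Sigma$, the group $\CH_*(\Sigma\times X^+(Y'))$ is spanned by products of cycles on $\Sigma$ and classes from $Y'$. By excision and homotopy invariance, the same holds for $\Sigma\times R_y$.

Local sections of $M\to Y$ trivialize $R(Y,Y')\to Y$. In such a trivialization, the pullback of an $M$-equivariant vector bundle on $Y'$ is a pullback from the factor $R_y$. The Chern classes of these bundles generate $\CH^*(Y')$, so the statement holds over a dense open subset of $\Sigma$. We conclude by Noetherian induction.
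\end{proof}

\begin{proposition}\label{prop:gen}
Decorated strata span $\CH^*(\cM(Y,Y'))$, and the cycle class map is an isomorphism.
\end{proposition}

\begin{proof}
An open stratum is the quotient of $R(Y_0,Y_1)\times_{Y_1}\dots\times_{Y_{k-1}}R(Y_{k-1},Y_k)$ by $(\C^*)^k$. By Lemma~\ref{lem:kunneth}, evaluation classes span the Chow group of the fiber product. So the Chow ring of the quotient is generated by evaluation classes and by the Chern classes of the $k$ torsors. These are, up to sign, the classes $\psi$ of the $k$ factors. By \eqref{eq:LP}, they restrict to evaluation classes on the open stratum. The first assertion follows by excision.

The same argument shows that products of decorated strata span the Chow group of $\cM(Y,Y')^2$. Write the class of the diagonal as $\sum\xi_i\times\eta_i$. Then every Chow class or cohomology class $\zeta$ equals $\sum(\int\zeta\xi_i)\eta_i$, which proves the second assertion.
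\end{proof}

\subsection{Intersection numbers}

We take one variable $x_Z$ for every fixed-point component, and set
\[
\Lambda(x)=\sum_{Y<Z<Y'}x_ZD_Z-x_Y\psi-x_{Y'}\psi',\qquad
\mathbf V_{YY'}(\alpha)=\ev_*\bigl(e^{\Lambda(x)}\ev'^*\alpha\bigr).
\]
Thus $\mathbf V_{YY'}$ is a polynomial in $x$ with values in the linear maps $H^*(Y')\to H^*(Y)$.

\begin{proposition}\label{prop:pde}
The $\mathbf V_{YY'}$ are the only polynomials in the variables $x_Z$, $Y\le Z\le Y'$, that satisfy
\begin{gather*}
\partial_Z\mathbf V_{YY'}=\mathbf V_{YZ}\mathbf V_{ZY'}\quad(Y<Z<Y'),\\
\sum_{Y\le Z\le Y'}\partial_Z\mathbf V_{YY'}=0,\qquad
\sum_{Y\le Z\le Y'}a_Z\partial_Z\mathbf V_{YY'}=\mathbf V_{YY'}L-L\mathbf V_{YY'},
\end{gather*}
and whose value at $x=0$ is given by
\[
[Y'_v]\longmapsto\sum_{u\in Y,\ u\lessdot v=s_\beta u,\ \beta>0}\frac{[Y_u]}{\langle\beta,\lambda\rangle}.
\]
\end{proposition}

\begin{proof}
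By the formula for the normal bundle, $\Lambda(x)$ restricts on $D_Z$ to the sum of the classes $\Lambda(x)$ of the two factors. Flat base change gives the first equation, and \eqref{eq:LP} gives the other two. Since $a_Y\ne a_{Y'}$, they express every first derivative of $\mathbf V_{YY'}$ in terms of $\mathbf V_{YY'}$ and of shorter intervals. This proves uniqueness.

The coefficient of $[Y_u]$ in the initial value is $\int\ev^*[Y^u]\ev'^*[Y'_v]$. For dimension reasons, it vanishes unless $\dim X_v=\dim X_u+1$. The variety $X_v$ contains every orbit whose source it contains, and $X^u$ contains every orbit whose sink it contains. So a broken orbit from $Y^u$ to $Y'_v$ lies in $X^u\cap X_v$.

This intersection is empty unless $u\lessdot v$, and then it is the $T$-curve joining $u$ and $v$. It carries one broken orbit, with $\langle\beta,\lambda\rangle$ automorphisms. The multiplicity is $1$, because opposite Schubert cells are transversal.
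\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
By Propositions~\ref{prop:smooth} and~\ref{prop:gen}, only the last assertion remains. The formula for the normal bundles reduces an intersection number of decorated strata to integrals, over strata, of monomials in evaluation and cotangent classes. Each of these equals
\[
\pm\int_{Y_0}\alpha_0\,\Phi_1\bigl(\alpha_1\,\Phi_2(\cdots\Phi_k(\alpha_k))\bigr),
\]
where $\Phi_i$ is an iterated derivative of $\mathbf V_{Y_{i-1}Y_i}$ with respect to $x_{Y_{i-1}}$ and $x_{Y_i}$, evaluated at $0$.
\end{proof}

\begin{corollary}\label{cor:weyl}
If $X=G/B$ and $\lambda$ is regular, then $H^*(\cC(u,v),\R)\simeq A(u,v)$ for all $u<v$ in $W$, with $D_w$ corresponding to $\partial_w$.
\end{corollary}

\begin{proof}
Here the fixed points are isolated, so the $D_w$ generate the cohomology ring, by Proposition~\ref{prop:gen}. By Poincar\'e duality, this ring is $A(\mathbf V_{uv})$. The polynomial $\mathbf V_{uv}$ is homogeneous of degree $d(u,v)$. Euler's identity and Proposition~\ref{prop:pde} then give \eqref{eq:rec}, so $\mathbf V_{uv}=V_{uv}$.
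\end{proof}

\section{Chow rings of Bruhat intervals}

From now on $W$ is an arbitrary Coxeter group, and the previous section will not be used. We regard $V_{uv}$ as a polynomial on the space of functions $x\colon W\to\R$, and set $V_{uv}=0$ if $u\not<v$. By \eqref{eq:rec}, it is homogeneous of degree $d(u,v)$, and unchanged when we add a linear combination of $1$ and $a$ to $x$. We write
\[
[x]:=\sum_{w\in[u,v]} x_w\partial_w\in A^1(u,v).
\]
Since $[1]=[a]=0$, the ring $A(u,v)$ is generated by the $\partial_w$ with $u<w<v$.

\subsection{Restriction to the boundary}

\begin{lemma}\label{lem:split}
The polynomial $V_{uv}$ is nonzero. For $u<w<v$, we have $\partial_wV_{uv}=V_{uw}V_{wv}$, and $[x]\mapsto[x]\otimes1+1\otimes[x]$ induces an isomorphism of Poincar\'e duality algebras
\[
A(u,v)/\Ann(\partial_w)\simeq A(u,w)\otimes A(w,v).
\]
\end{lemma}

\begin{proof}
We prove the formula by induction on $d(u,v)$. By invariance, we may set $x_u=x_v=0$. The form $\sum_{u<w<v}V_{uw}V_{wv}\,dx_w$ is closed. In fact, for $w<w'$ both mixed derivatives equal $V_{uw}V_{ww'}V_{w'v}$, and for incomparable $w,w'$ both vanish. Its coefficients are homogeneous of degree $d(u,v)-1$, so its homogeneous primitive is the right-hand side of \eqref{eq:rec}.

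Differentiating along a maximal chain gives a product of numbers $\gamma>0$, so $V_{uv}\neq0$. The map to $A(u,w)\otimes A(w,v)$ is surjective, since both factors are generated by their interior variables. It is compatible with the integrals, which gives the isomorphism.
\end{proof}

\subsection{Linear relations}

\begin{lemma}\label{lem:wedge}
If $\ell(v)=\ell(u)+2$, then $\Omega(u,v):=\sum_{u<w<v}c(u,w)\wedge c(w,v)=0$.
\end{lemma}

\begin{proof}
We use induction on $\ell(v)$. Choose $s\in S$ with $vs<v$. By lifting, every $y\lessdot v$ other than $vs$ satisfies $ys<y$. Note that $c(ys,y's)=s\,c(y,y')$ whenever both pairs are covers, and that $\alpha_s^\vee\wedge sc=\alpha_s^\vee\wedge c$ for every $c$.

If $u<us$, the middle elements are $us$ and $vs$. Setting $c=c(u,vs)$, we get $\Omega(u,v)=\alpha_s^\vee\wedge sc+c\wedge\alpha_s^\vee=0$.

If $us<u$, then $y\mapsto ys$ is a bijection from $(u,v)\setminus\{vs\}$ to $(us,vs)\setminus\{u\}$. The two omitted elements lie in these open intervals exactly when $u<vs$. They then contribute $c\wedge\alpha_s^\vee$ and $\alpha_s^\vee\wedge c$, respectively, and these terms are exchanged by $s$. Hence $\Omega(u,v)=s\,\Omega(us,vs)=0$.
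\end{proof}

\begin{lemma}\label{lem:null}
For every $f\in\cN$, we have $[f]=0$ in $A(u,v)$.
\end{lemma}

\begin{proof}
Let $f=f_\mu$, and set $N_{uv}=\sum_wf(w)\partial_wV_{uv}$. This vanishes if $d(u,v)=0$. If $d(u,v)=1$, then \eqref{eq:rec} and \eqref{eq:chev} give
\[
(a_v-a_u)N_{uv}=\langle\mu\wedge\rho,\Omega(u,v)\rangle=0.
\]
If $d(u,v)\ge2$, then by induction $\partial_wN_{uv}=N_{uw}V_{wv}+V_{uw}N_{wv}=0$ for $u<w<v$. Since $N_{uv}$ is invariant under translation by $1$ and $a$, it is constant. Being homogeneous of positive degree, it is zero.
\end{proof}

\begin{definition}\label{def:ample}
A function $x$, or its class $[x]$, is \emph{ample} on $[u,v]$ if, for all $u\le y<y'\le v$, there exists an $f\in\cN$ such that $x-f$ vanishes at $y$ and $y'$ and is positive on $(y,y')$.
\end{definition}

Ample functions form a convex cone, which contains $-a^2$. They remain ample on subintervals. By Lemma~\ref{lem:null}, an ample class is a positive combination of the $\partial_w$ with $u<w<v$.

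\begin{example}
Let $W=S_3$, with $\langle\alpha_s,\lambda\rangle=\langle\alpha_t,\lambda\rangle=1$. On the whole group, the intersection matrix of $\partial_s,\partial_t,\partial_{st},\partial_{ts}$ is
\[
\frac12\begin{pmatrix}-1&0&1&2\\0&-1&2&1\\1&2&-1&0\\2&1&0&-1\end{pmatrix}.
\]
Its eigenvalues are $1,0,-1,-2$. So the Hilbert series is $1+3q+q^2$, and the form on $A^1$ has signature $(1,2)$.
\end{example}

\section{Decomposition along a simple reflection}

\begin{setup}\label{set:s}
We fix $s\in S$ and set $J=\{w\in W\mid w<ws\}$. Then $W$ is the disjoint union of the \emph{cosets} $\{w,ws\}$, $w\in J$, which we order like $J$. By \cite[Sections~2.2 and~2.5]{BB}:
\begin{itemize}
\item the projection to the cosets preserves the order;
\item for $u,v\in J$, the conditions $u\le v$, $us\le vs$ and $u\le vs$ are equivalent;
\item any two elements $u<v$ of $J$ are joined by a chain of covers inside $J$.
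\end{itemize}
A function is \emph{flat} if it is constant on every coset. For $w\in J$, we set
\[
\beta_w:=a_{ws}-a_w=1/\gamma_{w,ws},\qquad \ol\partial_w:=\partial_w+\partial_{ws}.
\]
Let $b=f_\mu$, where $\mu$ vanishes on $\alpha_s^\vee$ and equals $1$ on the other simple coroots. Then $b\in\cN$ is flat, and it is strictly increasing on $J$ by \eqref{eq:chev}. We set $\omega:=-b^2$.
\end{setup}

\subsection{The common contraction}

\begin{lemma}\label{lem:flat}
Let $u<v$ be elements of $J$. On the space of flat functions, we have
\[
V_{uv}=V_{us,vs}=:\ol V_{uv},\qquad V_{u,vs}=0,\qquad \partial_{vs}V_{u,vs}=-\ol V_{uv}/\beta_v.
\]
Moreover, $\ol\partial_w\ol V_{uv}=\ol V_{uw}\ol V_{wv}$ for $w\in J\cap(u,v)$.
\end{lemma}

\begin{proof}
We use induction on $\ell(v)-\ell(u)$. For $y\in\{u,us\}$, $y'\in\{v,vs\}$ and $w\in J\cap(u,v)$, Lemma~\ref{lem:split} gives
\[
\ol\partial_wV_{yy'}=V_{yw}V_{wy'}+V_{y,ws}V_{ws,y'}.
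\]
On flat functions, this equals $\ol V_{uw}\ol V_{wv}$ for $(y,y')=(u,v)$ or $(us,vs)$, and it vanishes for $(y,y')=(u,vs)$.

So the restrictions of $V_{uv}-V_{us,vs}$ and of $V_{u,vs}$ do not depend on the interior cosets. They are invariant under translation by $1$ and $b$, by Lemma~\ref{lem:null}, hence constant. The second has positive degree, so it vanishes. The first also has positive degree unless $u\lessdot v$, and in that case it is $\gamma_{uv}-\gamma_{us,vs}=0$.

Finally, $a-\sum_{w\in J}\beta_w\delta_{ws}$ is flat and $[a]=0$. Hence $\sum_{w\in J\cap[u,v]}\beta_w\partial_{ws}V_{u,vs}$ vanishes on flat functions. There the term $w=u$ equals $\ol V_{uv}$, and the interior terms vanish. This gives the formula for $\partial_{vs}V_{u,vs}$.
\end{proof}

We set $\ol A(u,v):=A(\ol V_{uv})$. As in Lemma~\ref{lem:split}, the polynomial $\ol V_{uv}$ is nonzero, the interior $\ol\partial_w$ generate $\ol A(u,v)$, and
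\begin{equation}\label{eq:bar}
\ol A(u,v)/\Ann(\ol\partial_w)\simeq\ol A(u,w)\otimes\ol A(w,v),\qquad
[\omega]=\sum_{w\in J\cap(u,v)}(b_w-b_u)(b_v-b_w)\ol\partial_w.
\end{equation}
For these rings, HL and HR will always refer to the class $[\omega]$.

\subsection{Blowups}

\begin{construction}\label{con:tower}
Let $u<v$ be elements of $J$, and let $t\in\{v,vs\}$. We list the elements of $J\cap(u,v)$ as $w_1,\dots,w_m$, with larger elements first, and put $w_0=v$. For $0\le i\le m$, let $U_i$ be the span of the flat functions and of $\delta_{w_0s},\dots,\delta_{w_is}$. Let $B_i\subset A(u,t)$ be the subalgebra generated by the classes of $U_i$. Every function on $[u,t]$ differs from an element of $U_m$ by a multiple of $a$, so $B_m=A(u,t)$. For $i\ge1$, we set
\[
E_i:=\partial_{w_is},\qquad C_i:=\ol A(u,w_i)\otimes A(w_is,t).
\]
If $w_is\not\le t$, we understand that $E_i=0$ and $C_i=0$.
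\end{construction}

\begin{proposition}\label{prop:blowup}
Every $B_i$ is a Poincar\'e duality algebra for the integral of $A(u,t)$. For $i\ge1$, there is an orthogonal decomposition
\[
B_i=B_{i-1}\oplus E_iB_{i-1}.
\]
The rule $[x]\mapsto[x]\otimes1+1\otimes[x]$ identifies $B_{i-1}/\Ann(E_i)$ with $C_i$, and
\begin{equation}\label{eq:E2}
\int E_i^2p=-\frac1{\beta_{w_i}}\int_{C_i}p\qquad(p\in B_{i-1}).
\end{equation}
If $t=v$, then $B_0=\ol A(u,v)$. If $t=vs$, then
\begin{equation}\label{eq:bundle}
B_0=\ol A(u,v)[E_0]/(E_0^2-\ol\partial_vE_0),\qquad \int E_0p=-\frac1{\beta_v}\int_{\ol A(u,v)}p,
\end{equation}
where $E_0=\partial_{vs}$.
\end{proposition}

\begin{proof}
We use descending induction on $i$, assuming that $B_i$ satisfies Poincar\'e duality. Write $w=w_i$ and $E=E_i$. We may assume that $ws<t$.

We first find a quadratic equation for $E$. Let $z$ be the function equal to $\delta_{ws}-(a-a_w)/\beta_w$ on the cosets $\ge w$, and to zero elsewhere. It vanishes at $w$ and at $ws$, so it is supported on the cosets $>w$. Hence $[z]\in B_{i-1}$. The function $\delta_{ws}-z$ is zero on $[u,w]$, and agrees with an element of $\cN$ on $[w,t]$. By Lemmas~\ref{lem:split} and~\ref{lem:null},
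\[
(\ol\partial_w-E)(E-[z])=\partial_w(E-[z])=0.
\]
It follows that $B_i=B_{i-1}+EB_{i-1}$.

The functions in $U_{i-1}$ are flat on $[u,ws]$. So, by Lemma~\ref{lem:flat}, the following identities hold on $U_{i-1}$:
\[
\partial_{ws}V_{ut}=V_{u,ws}V_{ws,t}=0,\qquad
\partial_{ws}^2V_{ut}=-\beta_w^{-1}\,\ol V_{uw}V_{ws,t}.
\]
The first says that $B_{i-1}$ is orthogonal to $EB_{i-1}$. The pairing on $B_i$ is nondegenerate, so the sum is direct and the pairing is nondegenerate on both summands. In particular, $B_{i-1}$ satisfies Poincar\'e duality.

The second identity is \eqref{eq:E2}, for $p\in\Sym(U_{i-1})$. The map $\Sym(U_{i-1})\to C_i$ is surjective. In fact, $U_{i-1}$ contains the flat functions, and it contains $\delta_y$ for every $y\in(ws,t)$, since the coset of $y$ is larger than $w$. Thus $EB_{i-1}$ and $C_i$ are both the quotient of $\Sym(U_{i-1})$ by the radical of the form $\int E^2pp'$. This completes the inductive step.

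If $t=v$, then $B_0$ is generated by flat functions, and its integral is given by $\ol V_{uv}$. So $B_0=\ol A(u,v)$.

If $t=vs$, then $\partial_vV_{u,vs}=V_{uv}/\beta_v$ does not involve $x_{vs}$. Hence $(\ol\partial_v-E_0)E_0=0$. This relation and Lemma~\ref{lem:flat} show that the two algebras in \eqref{eq:bundle} induce the same integral on $\Sym(U_0)$. Both satisfy Poincar\'e duality, so they are equal.
\end{proof}

\subsection{Transfer of the Hodge--Riemann relations}

\begin{lemma}\label{lem:ample}
For every interval $I$, there exists an $\eta>0$ with the following property. Suppose that $w\mapsto\epsilon_w\in[0,\eta]$ is strictly increasing on the cosets meeting $I$. Then $x=\omega-\sum_w\epsilon_w\beta_w\delta_{ws}$ is ample on $I$.
\end{lemma}

\begin{proof}
Let $y<y'$ be elements of $I$, in the cosets $w\le w'$. If $w=w'$, then $(y,y')$ is empty and there is nothing to prove. Otherwise, choose $\theta\in(\epsilon_w,\epsilon_{w'})$. Let $x'$ be obtained from $x+\theta a$ by adding the combination of $1$ and $b$ that makes it vanish at $y$ and $y'$. Then
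\[
x'_{ws}-x'_w=(\theta-\epsilon_w)\beta_w>0,\qquad
x'_{w'}-x'_{w's}=(\epsilon_{w'}-\theta)\beta_{w'}>0.
\]
So $x'$ is positive at the elements of $(y,y')$ lying in these two cosets. On the intermediate cosets, $x'$ tends to $(b-b_w)(b_{w'}-b)>0$ as $\eta\to0$.
\end{proof}

\begin{proposition}\label{prop:transfer}
In the situation of Construction~\ref{con:tower}, assume that every $\ol A(u,w_i)$ satisfies HR, and that every nonzero $A(w_is,t)$ satisfies HR for all ample classes, where $1\le i\le m$.
\begin{enumerate}
\item If $t=v$ and $\ol A(u,v)$ satisfies HL, then there is an ample class $L$ such that $(A(u,v),L)$ satisfies HR if and only if $\ol A(u,v)$ does.
\item If $t=vs$ and $\ol A(u,v)$ satisfies HR, then $A(u,vs)$ satisfies HR for some ample class.
\end{enumerate}
\end{proposition}

\begin{proof}
We will choose successively small numbers $\epsilon_0>\epsilon_1>\dots>\epsilon_m>0$, and set
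\[
x_i=\omega-\sum_{j\le i}\epsilon_j\beta_{w_j}\delta_{w_js}\in U_i.
\]
By Lemma~\ref{lem:ample}, if $\epsilon_0$ is small, then $x_{i-1}$ is ample on $[w_is,t]$ and $x_m$ is ample on $[u,t]$.

In case (1), we have $(B_0,[x_0])=(\ol A(u,v),[\omega])$. In case (2), put $\xi=-\epsilon_0\beta_vE_0$. By \eqref{eq:bundle}, $\xi^2=-\epsilon_0\beta_v\ol\partial_v\xi$ and $\int\xi p=\epsilon_0\int p$. Divide the integral by $\epsilon_0$, and let $\epsilon_0\to0$. Then $(B_0,[x_0])$ tends to
\[
\bigl(\ol A(u,v)\otimes\R[\xi]/(\xi^2),\ [\omega]+\xi\bigr).
\]
By Lemma~\ref{lem:std}, it satisfies HR for small $\epsilon_0$.

Now suppose that $(B_{i-1},[x_{i-1}])$ satisfies HL. By hypothesis, $C_i$ satisfies HR for $[x_{i-1}]$. By Proposition~\ref{prop:blowup}, $B_i$ is the orthogonal sum of $B_{i-1}$ and of a copy of $C_i$, with degrees raised by $1$ and the sign of the pairing reversed. Both summands are stable under $[x_{i-1}]$. The shift and the change of sign cancel in the Hodge--Riemann relations. Therefore $(B_i,[x_{i-1}])$ satisfies HL, and it satisfies HR if and only if $(B_{i-1},[x_{i-1}])$ does. For small $\epsilon_i$, the same is true of $(B_i,[x_i])$. We conclude by taking $L=[x_m]$.
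\end{proof}

\begin{remark}\label{rem:mirror}
Let us reverse the Bruhat order, exchange the roles of $w$ and $ws$, and replace $a,b$ by $-a,-b$. This leaves unchanged the polynomials $V$, the space $\cN$, the numbers $\beta_w$, the function $\omega$, the notion of ampleness, and the properties listed in Setup~\ref{set:s}. By Lemma~\ref{lem:flat}, it also preserves $\ol V$. The proofs of this section use nothing else. So the case $t=v$ of Propositions~\ref{prop:blowup} and~\ref{prop:transfer} also holds for $A(us,vs)$, with
\[
B_0=\ol A(u,v)\qquad\text{and centers}\qquad A(us,w)\otimes\ol A(w,v),\quad w\in J\cap(u,v).
\]
\end{remark}

\section{Hodge theory and Hilbert series of the Chow ring}

\begin{theorem}\label{thm:HR}
For all $y<t$ in $W$, the ring $A(y,t)$ satisfies HR for every ample class.
\end{theorem}

\begin{proof}
We use induction on $\ell(t)$ and, for fixed $t$, on $d(y,t)$. The case $d(y,t)=0$ holds because $\gamma_{yt}>0$. Assume that $d(y,t)>0$. By induction and Lemmas~\ref{lem:split} and~\ref{lem:std}, the ring $A(y,t)$ satisfies HL for every ample class. The ample cone is convex, so it is enough to find one ample class satisfying HR. Choose $s\in S$ with $v:=ts<t$, and use Setup~\ref{set:s}.

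We claim that $\ol A(u,w)$ satisfies HR for all $u<w\le v$ in $J$. We prove this by induction on $d(u,w)$. By \eqref{eq:bar} and Lemma~\ref{lem:std}, the ring $\ol A(u,w)$ satisfies HL. Since $\ell(w)<\ell(t)$, the theorem is known for all intervals with top element $w$. So Proposition~\ref{prop:transfer}(1) applies to $A(u,w)$, and it transfers HR from $A(u,w)$ to $\ol A(u,w)$.

Now let $\{u,us\}$ be the coset of $y$; then $u<v$. If $y=us$, the factors $A(us,w)$ of the centers have top element $w<v$. So Remark~\ref{rem:mirror} transfers HR from $\ol A(u,v)$ to $A(us,vs)$. If $y=u$, the factors $A(ws,t)$ of the centers satisfy $d(ws,t)<d(y,t)$, and we apply Proposition~\ref{prop:transfer}(2).
\end{proof}

\begin{theorem}\label{thm:hilb}
The Hilbert series of $A(y,t)$ is $H_{yt}$.
\end{theorem}

\begin{proof}
Let $h$ be the matrix of Hilbert series of the rings $A(y,t)$, with $1$ on the diagonal and $0$ where $y\not\le t$. Fix $s\in S$, and let $\ol h$ be the analogous matrix of the rings $\ol A$, indexed by $J$. We split any matrix indexed by $W$ into four blocks indexed by $J$, writing $h^{ij}_{uv}=h_{us^i,vs^j}$ for $i,j\in\{0,1\}$. Proposition~\ref{prop:blowup} and Remark~\ref{rem:mirror} give
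\begin{equation}\label{eq:hilb}
h^{00}=\ol h+q(\ol h-1)h^{10},\qquad
h^{01}=\ol h+q(\ol h-1)h^{11},\qquad
h^{11}=\ol h+qh^{10}(\ol h-1).
\end{equation}

We show that $H$ satisfies the same equations. By \eqref{eq:chowpol}, $H=(1-\widehat R)^{-1}$, where $\widehat R_{yt}=R_{yt}/(q-1)$ for $y<t$, and the other entries are zero. The recursion for the $R$-polynomials \cite[Theorem~5.1.1]{BB} reads
\[
R^{11}=R^{00},\qquad R^{01}=(q-1)R^{00}+qR^{10}.
\]
Setting $r=\widehat R^{00}$ and $r'=\widehat R^{10}$, we get
\[
H^{-1}=\begin{pmatrix}1-r&-1-(q-1)r-qr'\\-r'&1-r\end{pmatrix}.
\]
Put $\sigma=r+r'$. The sum of the two block rows is $(1-\sigma,-q\sigma)$, and the sum of the two block columns has entries $-q\sigma$ and $1-\sigma$. Hence
\[
(1-\sigma)H^{0j}-q\sigma H^{1j}=1\quad(j=0,1),\qquad H^{11}(1-\sigma)-qH^{10}\sigma=1.
\]
These are the equations \eqref{eq:hilb}, with $H$ in place of $h$ and $\ol H:=(1-\sigma)^{-1}$ in place of $\ol h$.

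We conclude by induction on $\ell(t)$. Choose $s$ with $v=ts<t$. The matrices $h$ and $H$ agree in the columns indexed by elements $\le v$. By induction on $\ell(w)-\ell(u)$, the first equation gives $\ol h_{uw}=\ol H_{uw}$ for all $u\le w\le v$ in $J$. The third equation then gives $h^{11}_{uv}=H^{11}_{uv}$ for all $u$, and the second gives $h^{01}_{uv}=H^{01}_{uv}$.
\end{proof}

Theorem~\ref{thm:main2} follows from Theorems~\ref{thm:HR} and~\ref{thm:hilb}.

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The map $p\mapsto p\cdot V_{uv}$ identifies $A^k(u,v)$ with the span of the derivatives of order $k$. The matrix $H$ determines the $R$-polynomials, and these determine the Kazhdan--Lusztig polynomials \cite{KL}. This proves (1). For (2), take the quotient of $A(u,v)$ by an ample class, and use HL. Statement (3) follows from the surjection of Lemma~\ref{lem:split}.
\end{proof}

\begin{thebibliography}{BHMPW22}

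\bibitem[AHK18]{AHK}
K.~Adiprasito, J.~Huh, and E.~Katz, \emph{Hodge theory for combinatorial geometries}, Ann.\ of Math.~(2) \textbf{188} (2018), 381--452.

\bibitem[BB05]{BB}
A.~Bj\"orner and F.~Brenti, \emph{Combinatorics of Coxeter groups}, Grad.\ Texts in Math., vol.~231, Springer, 2005.

\bibitem[BHMPW22]{BHMPW}
T.~Braden, J.~Huh, J.~Matherne, N.~Proudfoot, and B.~Wang, \emph{A semi-small decomposition of the Chow ring of a matroid}, Adv.\ Math.\ \textbf{409} (2022), 108646.

\bibitem[BL21]{BL}
P.~Br\"and\'en and J.~Leake, \emph{Lorentzian polynomials on cones and the Heron--Rota--Welsh conjecture}, arXiv:2110.00487.

\bibitem[Bri05]{Bri}
M.~Brion, \emph{Lectures on the geometry of flag varieties}, in: \emph{Topics in cohomological studies of algebraic varieties}, pp.~33--85, Birkh\"auser, 2005.

\bibitem[DP83]{DP}
C.~De~Concini and C.~Procesi, \emph{Complete symmetric varieties}, in: \emph{Invariant theory}, pp.~1--44, Lecture Notes in Math., vol.~996, Springer, 1983.

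\bibitem[EW14]{EW}
B.~Elias and G.~Williamson, \emph{The Hodge theory of Soergel bimodules}, Ann.\ of Math.~(2) \textbf{180} (2014), 1089--1136.

\bibitem[FMV24]{FMV}
L.~Ferroni, J.~Matherne, and L.~Vecchi, \emph{Chow functions for partially ordered sets}, arXiv:2411.04070.

\bibitem[FP97]{FP}
W.~Fulton and R.~Pandharipande, \emph{Notes on stable maps and quantum cohomology}, Proc.\ Sympos.\ Pure Math., vol.~62, Part~2, pp.~45--96, Amer.\ Math.\ Soc., 1997.

\bibitem[GP99]{GP}
T.~Graber and R.~Pandharipande, \emph{Localization of virtual classes}, Invent.\ Math.\ \textbf{135} (1999), 487--518.

\bibitem[Hom26]{Hom}
\emph{Homogeneity of convex rationally connected varieties}, preprint, arXiv:2612.40929.

\bibitem[Kap93]{Kap}
M.\,M.~Kapranov, \emph{Chow quotients of Grassmannians.~I}, Adv.\ Soviet Math., vol.~16, Part~2, pp.~29--110, Amer.\ Math.\ Soc., 1993.

\bibitem[KL79]{KL}
D.~Kazhdan and G.~Lusztig, \emph{Representations of Coxeter groups and Hecke algebras}, Invent.\ Math.\ \textbf{53} (1979), 165--184.

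\bibitem[LP04]{LP}
Y.-P.~Lee and R.~Pandharipande, \emph{A reconstruction theorem in quantum cohomology and quantum $K$-theory}, Amer.\ J.\ Math.\ \textbf{126} (2004), 1367--1379.

\bibitem[McM93]{McM}
P.~McMullen, \emph{On simple polytopes}, Invent.\ Math.\ \textbf{113} (1993), 419--444.

\bibitem[MM15]{MM}
A.~Musta\c t\u a and A.~Musta\c t\u a, \emph{Gromov--Witten invariants for varieties with $\C^*$ action}, preprint, 2015.

\bibitem[OS26]{OS}
G.~Occhetta and L.\,E.~Sol\'a~Conde, \emph{Chow quotients of $\C^*$-actions on convex varieties}, \'Epijournal G\'eom.\ Alg\'ebrique \textbf{10} (2026), Article~16.

\bibitem[PK93]{PK}
A.\,V.~Pukhlikov and A.\,G.~Khovanskii, \emph{A Riemann--Roch theorem for integrals and sums of quasipolynomials over virtual polytopes}, St.\ Petersburg Math.~J.\ \textbf{4} (1993), 789--812.

\bibitem[Rea04]{Rea}
N.~Reading, \emph{The $cd$-index of Bruhat intervals}, Electron.\ J.\ Combin.\ \textbf{11} (2004), R74.

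\bibitem[Tha99]{Tha}
M.~Thaddeus, \emph{Complete collineations revisited}, Math.\ Ann.\ \textbf{315} (1999), 469--495.

\end{thebibliography}
\end{document}
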